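\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{deft}{Definition}
\theoremstyle{remark}
\newtheorem{rque}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\dph}{\partial_\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title{On the confinement of a tokamak plasma\\ by a twisted magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional Vlasov--Poisson system, with any number of species, in a tokamak field of strength $1/\e$. In a purely toroidal field, every solution leaves a fixed neighbourhood of a local equilibrium within the drift time $O(1/\e)$. We prove that a twisted field with magnetic shear confines the plasma for a time $\e^{-1-\alpha}$, $\alpha>0$, provided that a linear equation for the trapped particles has at most polynomial growth. The result holds for weak solutions and for perturbations of size $\e$ with no symmetry or smoothness. We verify the linear condition for dilute plasmas in the standard tokamak of large aspect ratio, and at any density in a magnetic well. Conversely, a growing trapped-particle mode gives nonlinear growth.
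\end{abstract}

\section{Introduction}

\subsection{Confinement by a twisted field}

A strong toroidal magnetic field ties charged particles to its field lines, but it does not hold a plasma. The particles drift across the lines, the charges separate, and the resulting electric field pushes the plasma outwards. This is why the field lines of a tokamak are twisted. We examine this principle on the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+\frac Zm\Big(-\nabla V+\frac{v\times B}{\e}\Big)\cdot\nabla_vf=0,\qquad
-\lambda^2\Delta V=\rho:=\int Zf\,dv+\rho_b,
\end{equation}
with $x,v\in\mathbb R^3$. There are finitely many species, with masses $m>0$ and charges $Z\ne0$. We treat the species as an extra discrete variable, so that \emph{integrals in $v$ include a sum over species}. The small parameter $\e$ is the Larmor radius, $\lambda>0$ is the Debye length, and $\rho_b$ is a fixed background charge, which may be zero.

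Han-Kwan \cite{HK} analysed a two-dimensional, two-temperature model with an untwisted field. He proved nonlinear stability on the inner side of the torus. On the outer side he proved instability or stability according to the temperature gradient (see also \cite{ZHR}). He ended with the problem of proving overall confinement when the field is twisted, which is the problem treated here.

For one particle, or for an axisymmetric solution, confinement follows from the conservation of the canonical toroidal momentum \cite{Wes}. Confined steady states were constructed in \cite{BGS}. Stability theorems are available in symmetric classes: a linear one for Vlasov--Maxwell in a solid torus \cite{NS}, and a nonlinear one in a straight cylinder \cite{KW}. A plasma can also be kept away from a wall by a field that is infinite there \cite{CCM}. Drift asymptotics have been justified for single particles \cite{BG}, for a given electric field \cite{FR}, and for straight field lines \cite{Bos}.

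Without symmetry, the electric field of the plasma moves particles across the magnetic surfaces, and this releases free energy which can amplify the field. The free-energy method of Fowler \cite{Fow}, developed for gyrokinetics by Helander and Plunk \cite{HP}, bounds the growth rate by $O(\e)$ in our units. It thus controls a perturbation of size $\e$ for a time $O(\e^{-1}|\log\e|)$. Up to the logarithm this is the drift time, or Bohm time, which is the time in which the untwisted field fails. We know of no earlier theorem that goes beyond it for a neutral plasma in a bounded toroidal field without a symmetry assumption on the solution.

\subsection{Objectives and results}

Let $(R,\varphi,z)$ be cylindrical coordinates. Write $R=R_0+r\cos\theta$, $z=r\sin\theta$, and let $\cT=\{r\le r_0\}$ with $r_0<R_0$. The field $B$ is smooth, bounded and axisymmetric, with poloidal part $\nabla\psi\times\nabla\varphi$. In $\cT$ it has the form proposed in \cite{HK}:
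\[
B=\frac{\beta(r)}R\,b,\qquad b=\sqrt{1-r^2\iota(r)^2}\;e_\varphi+r\iota(r)\,e_\theta,\qquad \psi'(r)=r\beta\iota .
\]
Here $\beta,\iota$ are smooth positive functions of $r^2$, with $r\iota<1$. Outside $\cT$ we only require $\psi\ge\psi(r_0)$ and $\psi\ge cR^2-C$ for some $c>0$, as for a uniform vertical field at infinity. The safety factor is
\[
q(r)=\frac{\sqrt{1-r^2\iota^2}}{\iota\sqrt{R_0^2-r^2}} .
\]
We assume that the field has \emph{shear}: for some $\kappa>0$,
\begin{equation}\label{shear}
|\{r\in[0,r_0]:|q(r)-q_0|\le\eta\}|\le C\eta^\kappa\qquad\text{for all }q_0\in\mathbb R,\ \eta>0 .
\end{equation}
This holds whenever $q$ is analytic and not constant.

With $H=m|v|^2/2$, we consider the local equilibria
\[
F^0=G\Big(\frac{E(\psi)-H}{T(\psi)}\Big).
\]
The smooth functions $G,E,T$ may depend on the species. We assume that $G=0$ on $(-\infty,0]$, $G'>0$ on $(0,\infty)$ and $G(\infty)=\infty$. The functions $E$ and $T>0$ have compactly supported derivatives, and $E<0$ on $[\psi(r_0),\infty)$. Thus $F^0$ is supported inside the torus. Taking $G(s)=ce^s$ for $s\ge1$ gives local Maxwellians with truncated tails, whose density and temperature profiles are free. We set $\rho_b=-\int ZF^0dv$. This is zero for a neutral ion--electron plasma, and it is a fixed ion background if only electrons are present.

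The corresponding invariant of the magnetic flow is
\[
F^\e=G\Big(\frac{E(P)-H}{T(P)}\Big),\qquad P=\psi+\e\frac mZRv_\varphi+(\e|v|-1)_+^3 .
\]
Here $P$ is the rescaled canonical momentum, modified only at speeds above $1/\e$. With $\Gamma(f)=\int_0^fG^{-1}$, the free energy of the perturbation is the energy--Casimir functional (compare \cite{Fow,Rein})
\[
W=\iint\Phi\,dx\,dv+\frac{\lambda^2}2\int|\nabla V|^2dx,\qquad
\Phi=T(P)\big(\Gamma(f)-\Gamma(F^\e)\big)+(H-E(P))(f-F^\e)\ge0 .
\]
For example, $W=O(\e^2)$ if $f=G\big((E(\psi)-H)/T(\psi)+\e\Upsilon\big)$, where $\Upsilon(x,v)$ is any bounded measurable function. We also write $d(t)=\iint(1+|v|^2)|f(t)-F^0|\,dx\,dv$.

\begin{deft}
Fix $f_{\max}>\sup F^0$. A weak solution is a distributional solution of \eqref{VP}, weakly continuous in time, with $0\le f\le f_{\max}$ and bounded mass, whose energy $\iint Hf+\frac{\lambda^2}2\int|\nabla V|^2$ is finite and never exceeds its initial value.
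\end{deft}

Arsenev's construction \cite{Ars} gives global weak solutions. It is unaffected by the magnetic force, which does no work and preserves volume. Our main conclusions are the following.

\begin{thm}\label{main}
\begin{enumerate}
\item (Confinement by a twisted field) Assume \eqref{shear} and one of the following conditions.
\begin{itemize}
\item[(A)] \emph{Standard tokamak.} In $\cT$, $B\cdot e_\varphi=R_0/R$. The radius $R_0$ exceeds a constant depending on $r_0$ and on the profile $q$, and $\lambda$ exceeds a constant depending on $B$ and $F^0$.
\item[(B)] \emph{Magnetic well.} $F^0$ is non-increasing in $r$, and at each radius where $\partial_rF^0\not\equiv0$ one has $\iota'\ge0$ and $\beta'/\beta\ge1/(R_0+r)$. The values of $\lambda$ and $R_0>r_0$ are arbitrary.
\end{itemize}
There are $\alpha,C>0$ such that, for all small $\e$, every weak solution with $W(0)\le\e^{2-\alpha}$ satisfies
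\begin{equation}\label{conf}
W(t)\le C(1+\e t)^{54}\big(W(0)+\e^2\big)\le\e\qquad\text{for }0\le t\le\e^{-1-\alpha}.
\end{equation}
During this time $d(t)\le C\e^{1/2}$, and the mass and kinetic energy outside $\cT$ are $O(\e)$.

\item (No confinement without twist) Keep $F^0\not\equiv0$ and $\rho_b$, but take $B=(R_0/R)e_\varphi$ in $\cT$. For every $\lambda$ there are $c,C>0$ such that, for $\e\le1$, every weak solution satisfies $\sup_{t\le C/\e}d(t)\ge c$.
\end{enumerate}
\end{thm}

The geometry, the profiles and $\lambda$ are all independent of $\e$. Condition (B) allows a flat core surrounded by an arbitrarily steep pedestal. For instance, one may take $\iota$ constant and different from $1/R_0$, and let $\beta$ increase fast enough across the pedestal.

Part 1 comes from a general criterion. Under \eqref{shear} alone, the growth of $W$ is controlled by a linear operator $\cL$ which involves only the magnetically trapped particles (Theorem \ref{crit}). An unstable eigenvalue of $\cL$ makes \eqref{conf} fail (Theorem \ref{inst}). This operator is the bounce-averaged model of Kadomtsev and Pogutse \cite{KP}, with Debye screening as in \cite{HC}. The stabilising mechanism in (B) is Rosenbluth's maximum-$J$ property \cite{Ros,HPP}. Part 2 is a version of the classical virial argument.

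The main difficulty is that the plasma carries waves with frequencies of order one. They need not decay, and weak solutions give no way to follow them over such long times. We show in Lemma \ref{fast} that the transport caused by these waves during a long interval is bounded by the free energy, whatever the length of the interval. Shear puts nearly all the transport of the untrapped particles into this form.

\subsection{Organization of the paper}

Section \ref{s2} describes the orbits and introduces $\cL$. Section \ref{s3} bounds its semigroup under (A) or (B). Section \ref{s4} proves the nonlinear criterion and part 1 of Theorem \ref{main}. Section \ref{s5} contains the converse and part 2.

\section{Guiding-centre motion and the reduced model}\label{s2}

Fix $v_*>1$ so large that $H\ge1+2\sup|E|$ for $|v|\ge v_*-1$, and let $K=\cT\times\{|v|\le v_*\}$. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(K)$. We write $\dph$ for the generator of the simultaneous rotations of $x$ and $v$ about the $z$-axis.

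For a parameter $N\ge2$, the symbol $N^*$ denotes a quantity bounded by $CN^p$. The exponent $p$ depends only on $\kappa$ and on the number of derivatives involved, which is finite throughout. A smooth function on $K$ is \emph{$N$-regular} if it and its derivatives are $O(N^*)$. If it depends on $t$, we require it to be Lipschitz in $t$, with the same bounds on its time derivative.

\subsection{Passing and trapped particles}

Let
\[
X_\e=v\cdot\nabla_x+\e^{-1}\Omega,\qquad \Omega=\tfrac Zm(v\times B)\cdot\nabla_v .
\]
Then $X_\e H=X_\e P=0$. Let $\Pi$ be the average over rotations of $v$ about $b$. The operator $\Omega$ is invertible on $\ker\Pi$, and both $\Pi$ and $\Omega^{-1}$ preserve $N$-regularity. Put $u=v\cdot b$, $v_\perp=v-ub$ and $\mu=|v_\perp|^2/(2|B|)$. On \emph{gyro-invariant} functions, that is, functions of $(x,u,\mu)$, we have
\[
X_0:=\Pi\,v\cdot\nabla_x=u\,b\cdot\nabla-\mu\,(b\cdot\nabla|B|)\,\partial_u .
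\]
The flow of $X_0$ preserves $K$ and its measure.

Define $\sigma$ by $\tan\frac\sigma2=\big(\frac{R_0-r}{R_0+r}\big)^{1/2}\tan\frac\theta2$. Then $R(R_0-r\cos\sigma)=R_0^2-r^2$, and
\[
|B|=B_0+2B_1\sin^2\tfrac\sigma2,\qquad h:=b\cdot\nabla\sigma=\frac{\iota\sqrt{R_0^2-r^2}}R,\qquad b\cdot\nabla\varphi=qh,
\]
where $B_0=\beta/(R_0+r)$ and $B_1=\beta r/(R_0^2-r^2)$. The flow conserves $r$, $\mu$ and
\[
k=\sin^2\tfrac\sigma2+\frac{u^2}{4\mu B_1},\qquad\text{with } H=m\mu(B_0+2B_1k).
\]
For $k>1$ the particle is \emph{passing}: $u$ keeps its sign, and $X_0=\nu(\partial_\sigma+q\dph)$ with $\nu=hu$. For $k<1$ it is \emph{trapped}. In this case $\zeta=\varphi-q\sigma$, with $|\sigma|<\pi$, is conserved. We define an angle $\xi$ by
\begin{equation}\label{xi}
\sin\tfrac\sigma2=\sqrt k\sin\xi,\qquad u=2\sqrt{\mu B_1k}\cos\xi ,
\end{equation}
and find $X_0=\nu\partial_\xi$ with $\nu=h\sqrt{\mu B_1(1-k\sin^2\xi)}$.

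The \emph{bounce average} $\overline\Psi$ is the average of $\Pi\Psi$ with respect to $d\xi/\nu$ for $k<1$, and is zero for $k>1$. It is an orthogonal projection in $L^2(K)$. Let $\pi_N$ be the projection on the toroidal modes $e^{in\varphi}$ with $0<|n|\le N$.

\begin{lem}\label{orb}
Assume \eqref{shear}. There is an $N$-regular cutoff $0\le c_N(r,\mu,k)\le1$, with support $K_N$ in the interior of $K$, such that $|K\cap\{c_N\ne1\}|\lesssim N^{-3}$. Set $\cP=c_N\pi_N\Pi$ and $\cA\Psi=\overline{\cP\Psi}$. Then:
\begin{enumerate}
\item If $\Psi$ is gyro-invariant, $N$-regular and supported in $K_N$, so is $e^{tX_0}\Psi$ for $|t|\le N$.
\item There is an antisymmetric operator $\cI=\cI\pi_N\Pi$, of norm $N^*$, with $X_0\cI=\cP-\cA$. It commutes with $e^{tX_0}$, with $\dph$, and with multiplication by functions of $(r,\mu,k)$. For $N'\ge N$, both $\cA$ and $\cI$ map $N'$-regular functions to $N'$-regular functions supported in $K_N$.
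\item If $U(x)$ has zero toroidal mean, then $\|U-\cP U\|\lesssim N^{-1}\|U\|_{H^1(\cT)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c_N$ be a product of cutoffs that vanishes when one of the quantities
\[
r,\quad r_0-r,\quad v_*-|v|,\quad\mu,\quad k,\quad|k-1|,\quad\operatorname{dist}(nq(r),\mathbb Z)\ \ (1\le n\le N)
\]
is below $\eta$, and equals $1$ when all exceed $2\eta$. At fixed $(x,\mu)$, each condition on $k$ confines $u^2$ to an interval of length $O(\eta)$. By \eqref{shear}, the removed set therefore has measure $O(\eta^{1/2}+N^2\eta^\kappa)$. This is $O(N^{-3})$ when $\eta$ is a suitable negative power of $N$.

On $K_N$ the above changes of variables, their inverses, $\nu$ and $1/\nu$ all have derivatives $O(N^*)$. The flow is given by $\int_{\xi(0)}^{\xi(t)}d\xi/\nu=t$, or by the same formula in $\sigma$, with $\varphi-q\sigma$ constant. Implicit differentiation proves 1.

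Define $\chi=\cI\Psi$ by $X_0\chi=\cP\Psi-\cA\Psi$ and $\overline\chi=0$. On a trapped orbit, $\chi$ is a primitive in $\xi$. On the passing set its $n$-th mode is
\[
\chi_n(\sigma)=\frac1{e^{2\pi inq}-1}\int_0^{2\pi}e^{inqs}\,\frac{(\cP\Psi)_n}{\nu}(\sigma+s)\,ds .
\]
These formulas give the bounds in 2. The commutation relations and the antisymmetry follow from the uniqueness of $\chi$ and from the same properties of $X_0$. Finally, 3 follows from $\|U-\pi_NU\|\le N^{-1}\|\dph U\|$ and $\|(1-c_N)U\|\lesssim N^{-1}\|U\|_{L^6(\cT)}$.
\end{proof}

\subsection{The precession of trapped particles}

Trapped orbits turn slowly about the $z$-axis, with angular velocity $\e\omega$, where
\begin{equation}\label{om}
\omega=\frac{H\gamma(r,k)}{Z\psi'(r)},\qquad
\gamma=\frac2{|v|^2}\,\overline{\Big(u^2\frac{\iota'}\iota+\mu|B|\Big(\frac{\beta'}\beta-\frac{\cos\theta}R\Big)\Big)} .
\end{equation}
Note that $|\omega|\lesssim1/r$. We need this classical fact in the following form.

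\begin{lem}\label{prec}
Let $\chi=\overline\chi$ be $N$-regular and supported in $K_N$. There is a function $\chi^\e$, linear in $\chi$ and supported in $K_N$, such that $\e^{-1}(\chi^\e-\chi)$ and $\e^{-2}(X_\e\chi^\e-\e\omega\dph\chi)$ are $N$-regular.
\end{lem}

\begin{proof}
For a gyro-invariant $c$ with $X_0c=0$, put $c_1=-\Omega^{-1}(v\cdot\nabla_xc)$ and $X_1c=\Pi(v\cdot\nabla_xc_1)$. Solve $X_0\chi_0=\overline{X_1\chi}-X_1\chi$, $\overline{\chi_0}=0$, by integration in $\xi$. Set
\[
\chi_2=-\Omega^{-1}(1-\Pi)\,v\cdot\nabla_x(\chi_1+\chi_0),\qquad \chi^\e=\chi+\e(\chi_1+\chi_0)+\e^2\chi_2 .
\]
Then $X_\e\chi^\e=\e\overline{X_1\chi}+\e^2v\cdot\nabla_x\chi_2$, and it remains to compute $\overline{X_1\chi}$.

The function $\chi$ depends only on $(c^j)=(H,r,\mu,\zeta)$. Since $v\cdot\nabla_xc^j=-\Omega c^j_1$,
\[
v\cdot\nabla_x\chi_1=\sum_j\partial_j\chi\;v\cdot\nabla_xc_1^j-\tfrac12\,\Omega\sum_{j,l}\partial_{jl}\chi\;c^j_1c^l_1 .
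\]
Hence $X_1\chi=\sum_j\partial_j\chi\,X_1c^j$. Clearly $X_1H=0$.

Let $O$ be the rotation $(r,\theta,\varphi)\mapsto(r,-\theta,-\varphi)$. Since $B(Ox)=-OB(x)$, the map $(x,v)\mapsto(Ox,-Ov)$ reverses the signs of $v\cdot\nabla_x$ and $\Omega$, and hence of $X_1$. It preserves $r,u,\mu$. So the axisymmetric functions $X_1r$ and $X_1\mu$ are odd in $\xi$, and their bounce averages vanish.

For $\zeta$, let $Y=b\times\nabla\zeta/|B|$. Then $Y\times B=\nabla\zeta$, so $\zeta_1=\frac mZ\,v\cdot Y$. Write $Y_{bb}=b\cdot(b\cdot\nabla)Y$. The $b$-component of $\operatorname{curl}(Y\times B)=0$ reads $|B|(\operatorname{div}Y-Y_{bb})=-Y\cdot\nabla|B|$. Therefore
\[
\tfrac ZmX_1\zeta=u^2Y_{bb}+\mu|B|(\operatorname{div}Y-Y_{bb})=u^2Y_{bb}-\mu\,Y\cdot\nabla|B| .
\]
We have $B=\nabla\psi\times\nabla\zeta$, so $Y\cdot\nabla\psi=-1$ and $Y\cdot\nabla\zeta=0$. In the coordinates $(r,\theta,\zeta)$ this gives $Y=-\partial_r/\psi'+pb$ for some function $p(x)$, and $b=\iota\partial_\theta$. The part $pb$ contributes $X_0(up)$, whose average is zero. Since $Y_{bb}=b\cdot[b,Y]$, the other part contributes $(u^2\iota'/\iota+\mu\,\partial_r|B|)/\psi'$. Thus $\overline{X_1\zeta}=\omega$. As $\partial_\zeta\chi=\dph\chi$, the lemma follows.
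\end{proof}

\subsection{The bounce-averaged model}

Regard $F^\e$ as a function $F(H,P)$, and evaluate the following coefficients at $P=\psi$:
\[
w=-F_H\ge0,\qquad a=-E'+(E-H)\frac{T'}T,\qquad \Theta=F_P+ZF_H\,\omega=-w(a+Z\omega).
\]
Let $\mathcal H$ be the space of $y=\overline y\in L^2(K)$ with zero toroidal mean. Write $|U|_1=\|\nabla U\|_{L^2(\mathbb R^3)}$. For $y\in\mathcal H$, define $U=U[y]\in\dot H^1(\mathbb R^3)$ by
\begin{equation}\label{Q}
\cQ(U,U'):=\lambda^2\int\nabla U\cdot\nabla U'\,dx+\la Z^2w(U-\overline U),U'\ra=\la Zy,U'\ra\quad\text{for all }U'\in\dot H^1 .
\end{equation}
The form $\cQ$ is symmetric and rotation invariant, and $\cQ(U,U)\ge\lambda^2|U|_1^2$. So $U[y]$ exists and has zero toroidal mean. By elliptic regularity, $|U[y]|_1+\|U[y]\|_{H^2(\cT)}\lesssim\|y\|$. In the slow time $\tau=\e t$, the reduced model is
\begin{equation}\label{lin}
\partial_\tau y=\cL y:=-\omega\dph y+\Theta\,\dph\overline{U[y]} .
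\end{equation}

The coefficients are $O(1/r)$ near the magnetic axis. However, the trapped velocities at a point have measure $O(r^{1/2})$, and $\int_\cT r^{-7/4}|U|^2\lesssim\|U\|^2_{H^1(\cT)}$ by the Sobolev inequality in each cross-section. Together with H\"older's inequality this gives
\begin{equation}\label{hardy}
\|r^{-9/8}\overline U\|\lesssim\|U\|_{H^1(\cT)},\qquad \|\Psi/r\|\le\|\Psi\|^{1/9}\|r^{-9/8}\Psi\|^{8/9}.
\end{equation}
In particular,
\begin{equation}\label{interp}
\|r^{-1}\dph\overline{U[y]}\|\lesssim|U[y]|_1^{1/9}\|y\|^{8/9}.
\end{equation}
Since $y\mapsto U[y]$ is compact into $\dot H^1$, the operator $\cL$ is a compact perturbation of the skew-adjoint operator $-\omega\dph$. It generates a group on $\mathcal H$.

\section{Linear stability of the trapped particles}\label{s3}

\begin{prop}\label{poly}
Under (A) or (B), $\|e^{\tau\cL}\|\lesssim(1+\tau)^{18}$ for $\tau\ge0$.
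\end{prop}

In case (A) the precession changes sign. We first check that it does so transversally.

\begin{lem}\label{trans}
In case (A) there is $c>0$ such that $|\gamma(r,k)|\le c$ implies $c\le k\le1-c$ and $|\partial_k\gamma|\ge c$.
\end{lem}

\begin{proof}
Here $\iota^{-2}=q^2(R_0^2-r^2)+r^2$ and $\beta=R_0(1-r^2\iota^2)^{-1/2}$. Let $R_0\to\infty$ with $q$ fixed. Then $\iota'/\iota\to-q'/q$, $R_0\beta'/\beta\to0$ and $\sigma-\theta\to0$, and the bounce weight becomes proportional to $(1-k\sin^2\xi)^{-1/2}d\xi$.

Let $D(k)\in(0,k)$ be the average of $k\cos^2\xi$ for this weight. In terms of the complete elliptic integrals with parameter $k$, $D=\mathbf E/\mathbf K-1+k$. Their derivative formulas give
\[
D'=\frac12-\frac{D^2}{2k(1-k)} .
\]
By \eqref{xi} and \eqref{om}, $-R_0\gamma$ converges to the Kadomtsev--Pogutse function
\[
\gamma_0=(2+4rq'/q)\,D+1-2k .
\]
The convergence is uniform, and it holds for the $k$-derivative on compact subsets of $0<k<1$, uniformly in $r$. Since $\gamma_0\to1$ as $k\to0$ and $\gamma_0\to-1$ as $k\to1$, it suffices to show that the zeros of $\gamma_0$ are simple.

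At a zero, $\partial_k\gamma_0=-D_1/D$, where $D_1=2D+(1-2k)D'$. For $k\le1/2$ we have $D^2<k(1-k)$, so $D'>0$ and $D_1>0$. Suppose that $D_1$ has a first zero $k>1/2$. At that point $D'=2D/(2k-1)>0$, so
\[
D''=-\frac{DD'}{k(1-k)}+\frac{(1-2k)D^2}{2k^2(1-k)^2}<0 .
\]
Hence $D_1'=(1-2k)D''>0$, which is impossible at a first zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
By density we may take $y_0$ in the domain of $\cL$, with $\|y_0\|=1$. Let $y=e^{\tau\cL}y_0$ and $U=U[y]$. Then
\[
y=e^{-\tau\omega\dph}(y_0+\Theta S),\qquad S(\tau)=\int_0^\tau e^{\tau'\omega\dph}\dph\overline U(\tau')\,d\tau' .
\]
Put $\Sigma=1+\|S/r\|$. Then $\|y\|\lesssim\Sigma$, and \eqref{interp} gives
\begin{equation}\label{Sig}
\Sigma'\lesssim|U|_1^{1/9}\Sigma^{8/9}.
\end{equation}

\emph{Case (B).} Since $\cos\theta/R\le1/(R_0+r)$, we have $Z\omega\ge0$ wherever $F_P\neq0$. As $F_P\le0$, it follows that $Z\omega\Theta\le0$. By \eqref{Q} and \eqref{lin},
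\[
\frac12\frac d{d\tau}\cQ(U,U)=\la Z\omega y,\dph\overline U\ra
=\frac d{d\tau}\Big(\la y_0,Z\omega S\ra+\frac12\la Z\omega\Theta S,S\ra\Big).
\]
Hence $|U|_1^2\lesssim\Sigma$. Then \eqref{Sig} gives $\Sigma'\lesssim\Sigma^{17/18}$, which proves the claim.

\emph{Case (A).} We claim that for any potential $U_n=\tilde U(r,\sigma)e^{in\varphi}$ and any non-real $\varsigma$,
\begin{equation}\label{sing}
\Big|\int_K\frac{Z\Theta\,|\overline{U_n}|^2}{\omega-\varsigma}\Big|\le C_*|U_n|_1^2,
\end{equation}
with $C_*$ independent of $n$, $\varsigma$ and $\lambda$. We use the fact that the Cauchy transform of a $C^{1/2}(\mathbb R)$ function, supported in a fixed interval, is bounded by a multiple of its $C^{1/2}$ norm.

The function $|\overline{U_n}|$ depends only on $(r,k)$. By $dv=2\pi|B|\,d\mu\,du$ and \eqref{xi}, the measure on the trapped set projects to $r^{3/2}\mathfrak m(r,k)H^{1/2}\,dr\,dk\,dH$, where $\mathfrak m$ is smooth in $k\in(0,1)$, uniformly in $r$. Write
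\[
\frac\Theta{\omega-\varsigma}=\frac{ZF_H\,H\gamma+Z\psi'F_P}{H\gamma-Z\psi'\varsigma},
\]
and split the $F_P$ term with a smooth cutoff in $\gamma$. For the $F_H$ term, and for the $F_P$ term where $|\gamma|\ge c/2$, we integrate first in $H$. This produces the Cauchy transforms of $H_+^{3/2}F_H$ and $H_+^{1/2}F_P$, so these terms are $O(\|\overline{U_n}\|^2)$.

Where $|\gamma|\le c$, we integrate first in $k$. By Lemma \ref{trans}, $\gamma$ can serve as the variable on a bounded number of intervals. The resulting factor $1/H$ is integrable against $H^{1/2}dH$, and we obtain the bound
\[
C\int_0^{r_0}\|\overline{U_n}\|^2_{C_k^{1/2}[c,1-c]}\,r\,dr\lesssim\int_0^{r_0}\|\tilde Ue^{inq\sigma}\|^2_{H^1_\sigma(-\pi,\pi)}\,r\,dr\lesssim|U_n|_1^2 .
\]
The first inequality uses $\overline{U_n}=e^{in\zeta}\,\overline{\tilde Ue^{inq\sigma}}$, formula \eqref{xi} and $H^1\subset C^{1/2}$. The second uses $|\partial_\sigma(\tilde Ue^{inq\sigma})|=|b\cdot\nabla U_n|/h$. This proves \eqref{sing}.

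Fix $\tau_1$, and replace $U$ by zero after $\tau_1$ in the definition of $S$. On the mode $n$, the Laplace transform turns $\overline U\mapsto e^{-\tau\omega\dph}S$ into multiplication by $(\omega-\varsigma)^{-1}$ with $\varsigma$ non-real. Apply Plancherel's theorem with the weight $e^{-\eta\tau}$, use \eqref{sing}, and let $\eta\downarrow0$. With \eqref{Q} we get
\[
\lambda^2\int_0^{\tau_1}|U|_1^2\le\int_0^{\tau_1}\la Zy,\overline U\ra\le C\int_0^{\tau_1}|U|_1+C_*\int_0^{\tau_1}|U|_1^2 .
\]
If $\lambda^2>C_*$, then $\int_0^{\tau_1}|U|_1^2\lesssim\tau_1$. Now \eqref{Sig} gives $\Sigma\lesssim(1+\tau)^9$.
\end{proof}

\section{On nonlinear stability}\label{s4}

\begin{thm}\label{crit}
Assume \eqref{shear}, and let $M(t)=\max\big(1+\e t,\ \sup_{0\le\tau\le\e t}\|e^{\tau\cL}\|\big)$. There is $\alpha_0>0$, depending only on $\kappa$, with the following property for small $\e$. If a weak solution has $W(0)\le\e^{2-\alpha_0}$, then
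\[
W(t)\le CM(t)^3\big(W(0)+\e^2\big)\qquad\text{as long as }M(t)\le\e^{-\alpha_0}.
\]
\end{thm}

The proof uses a time scale $\ell=\e^{-\alpha_1}$ and a truncation level $N=\ell^{\alpha_2}$, with $\alpha_2\le1$. The exponents hidden in $\ell^*$ and $N^*$ do not depend on $\alpha_1,\alpha_2$. We may therefore choose $\alpha_1$, and then $\alpha_2$, so small that for small $\e$
\begin{equation}\label{par}
\ell^*\e^{1/3}\le1,\qquad N^*\le\ell
\end{equation}
for each of the finitely many quantities $\ell^*$, $N^*$ that occur. The operators $\cP,\cA,\cI$ are taken at level $N$. We write $g=f-F^\e$. Until the end of Proposition \ref{key} we work on an interval $[0,t_*]$ and assume
\begin{equation}\label{boot}
\sup_{[0,t_*]}W\le\delta^2,\qquad \e\le\delta\le N\e,\qquad M:=M(t_*)\le N^{1/40}.
\end{equation}

\subsection{The free energy}

The function $\Gamma$ is uniformly convex on $[0,f_{\max}]$, so $\Phi\ge cg^2+(H-E(P))_+f$. If $x\notin\cT$ and $|v|\le v_*$, the assumptions on $\psi$ give $P\ge\psi(r_0)-o(1)$. Hence $H-E(P)\ge c(1+|v|^2)$ outside $K$, and
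\begin{equation}\label{coer}
\|g\|^2+\iint_{K^c}(1+|v|^2)f+|V|_1^2\lesssim W .
\end{equation}
We shall use the standard inequality, valid for bounded $f\ge0$ and $1\le p\le5/3$,
\begin{equation}\label{Lp}
\Big\|\int f\,dv\Big\|_{L^p}^p\lesssim\iint(1+|v|^2)f .
\end{equation}

Let $V^\circ$ be the potential obtained by deleting from $\rho$ the particles outside $K$. Its source is $\int Zg\mathbf 1_K\,dv$ plus a static axisymmetric term of size $O(\e)$. From \eqref{coer}, \eqref{Lp} and elliptic estimates,
\begin{equation}\label{Vo}
\|\nabla V\|_{L^3}+\|\nabla V^\circ\|_{H^1(\mathbb R^3)}\lesssim\delta,\qquad|V-V^\circ|_1\lesssim\delta^{5/3}.
\end{equation}
Let $V^\sharp$ be the mollification of $V$ by a radial kernel at scale $\ell^{-2}$. Then
\begin{equation}\label{Vs}
|V-V^\sharp|_1+\|(1-c_{\ell^2})\nabla V^\sharp\|\lesssim\delta\ell^{-2}.
\end{equation}
Since $X_\e F^\e=0$, we have $\partial_t\rho=-\operatorname{div}\int Zvg\,dv$, and this current is $O(\delta)$ in $L^1$. Hence $\delta^{-1}\nabla V^\sharp$ is $\ell$-regular, including in time.

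\begin{lem}\label{free}
For every weak solution there is a continuous function $\cR$, with $\cR(0)=0$, such that $W(t)\le W(0)+\cR(t)$. Under \eqref{boot},
\[
\cR(t)=-\e\int_0^t\la ag,\dph V\ra\,dt'+O(M\delta^{7/3}).
\]
\end{lem}

\begin{proof}
Up to a constant, $W$ is the energy plus $\iint(T(P)\Gamma(f)-E(P)f)$. The vector field in \eqref{VP} is divergence free and lies in $L^\infty_tW^{1,5/3}_{\rm loc}$. By DiPerna and Lions \cite{DL}, the bounded solution $f$ is continuous in time in $L^1_{\rm loc}$, and $\Gamma(f)$ solves the same transport equation. We test against $T(P)$ and $E(P)$, using cutoffs in $|x|$ and $|v|$. This gives the inequality with
\[
\cR(t)=-\int_0^t\iint\big(T'(P)\Gamma(f)-E'(P)f\big)\tfrac Zm\nabla V\cdot\nabla_vP .
\]
On the support of the integrand $P$ is bounded, so $R+\e|v|\lesssim1$ and $|\nabla_vP|\lesssim\e$. The integrand is thus $O(\e f|\nabla V|)$. It is integrable because $\int f\,dv\in L^{3/2}$ and $\nabla V\in L^3$.

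In $K$ we have $\frac Zm\nabla V\cdot\nabla_vP=\e\dph V$. We may subtract from the bracket its value at $F^\e$, which is axisymmetric. What remains is $(T'/T)\Phi+(a+O(\e))g$. The densities $\int\Phi\mathbf 1_Kdv$ and $\int f\mathbf 1_{K^c}dv$ are $O(\delta^{4/3})$ in $L^{3/2}$. For the first, this holds because it is bounded and $O(\delta^2)$ in $L^1$; for the second, it follows from \eqref{Lp}. Now \eqref{Vo} gives the result.
\end{proof}

We also need a sharp form of Young's inequality. Put $s=(E(P)-H)/T(P)$. The supremum of $g\Psi-\Phi$ over $f\ge0$ is attained at $f=G(s+\Psi/T)$, and it equals $\int_0^\Psi(G(s+\eta/T)-G(s))\,d\eta$. Since $G'(s)/T=w+O(\e)$, we obtain for $\|\Psi\|_\infty\le1$
\begin{equation}\label{young}
\la g,\Psi\ra\le W+\tfrac12\la w\Psi,\Psi\ra+C\big(\e+\|\Psi\|_\infty\big)\|\Psi\|_\infty^2 .
\end{equation}

\subsection{The fast oscillations}

For test functions $\Psi$ supported in $K$, equation \eqref{VP} reads
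\begin{equation}\label{weak}
\frac d{dt}\la g,\Psi\ra=\la g,(\partial_t+X_\e)\Psi\ra+\la ZF^\e_H\,v\cdot\nabla V+\e F^\e_P\,\dph V,\Psi\ra-\la g,\tfrac Zm\nabla V\cdot\nabla_v\Psi\ra .
\end{equation}
Let $\Psi$ be $\ell$-regular and $I=[t_0,t_1]\subset[0,t_*]$. If $\Pi\Psi=0$, we apply \eqref{weak} to $\e\Omega^{-1}\Psi$ and get
\begin{equation}\label{gyro}
\Big|\int_I\la g,\Psi\ra\,dt\Big|\le\ell^*\e\delta(1+|I|).
\end{equation}
If $\Pi\Psi=\Psi$ and $|I|\le\ell$, we combine \eqref{weak} with \eqref{gyro} for $(1-\Pi)v\cdot\nabla_x\Psi$ and get
\begin{equation}\label{dk}
\big[\la g,\Psi\ra\big]_{t_0}^{t_1}=\int_I\Big(\la g,(\partial_t+X_0)\Psi\ra-\la ZwX_0V,\Psi\ra\Big)dt+O(\ell^*\delta^2).
\end{equation}

The next lemma is the main estimate. Its right-hand side contains no factor $|I|$. It may be viewed as a nonlinear counterpart of the classical proportionality between the momentum and the energy that a wave gives to particles.

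\begin{lem}\label{fast}
Let $\Lambda$ be a symmetric operator of norm $N^*$ on gyro-invariant functions, commuting with $e^{tX_0}$ and with $w$. Suppose that it preserves the class of $\ell$-regular functions supported in $K_{\ell^2}$. If $|I|\le\ell$, then
\[
\Big|\int_I\la g,\Lambda ZX_0V\ra\,dt\Big|\le N^*\delta^2 .
\]
\end{lem}

\begin{proof}
We may assume $\|\Lambda\|\le1$ and prove the bound $C\delta^2$. Let
\[
j=Zc_{\ell^2}X_0V^\sharp,\qquad J(t)=\int_{t_0}^te^{(t'-t_0)X_0}j(t')\,dt' .
\]
By \eqref{Vs}, $\|j-ZX_0V\|\lesssim\delta\ell^{-2}$. Fix $t\in I$, and use \eqref{dk} on $[t_0,t]$ with the test function $t'\mapsto e^{(t-t')X_0}\Lambda j(t)$. By Lemma \ref{orb}, it is $\delta$ times an $\ell$-regular function. We obtain
\[
\la g(t),\Lambda j(t)\ra=\la g(t_0)-wJ(t),\Lambda J'(t)\ra+O(\delta^2/\ell+\ell^*\delta^3).
\]
Since $w\Lambda$ is symmetric, the main term is a time derivative. With $J=J(t_1)$, this gives
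\begin{equation}\label{exact}
\int_I\la g,\Lambda j\ra\,dt=\la g(t_0),\Lambda J\ra-\tfrac12\la wJ,\Lambda J\ra+O(\delta^2).
\end{equation}

When $\Lambda$ is the identity, the left-hand side is an exchange of energy with the field. Indeed, the continuity equation gives
\[
\int_I\iint Zg\,v\cdot\nabla V^\sharp=\frac{\lambda^2}2\Big[\int\nabla V\cdot\nabla V^\sharp dx\Big]_{t_0}^{t_1}=O(\delta^2).
\]
In this integral the region $K^c$ contributes $O(\ell^*\delta^3)$, by \eqref{coer}. The part of $K$ weighted by $1-c_{\ell^2}$ contributes $O(\delta^2/\ell)$, by \eqref{Vs}. The term $c_{\ell^2}v_\perp\cdot\nabla V^\sharp$ contributes $O(\ell^*\e\delta^2)$, by \eqref{gyro}. Hence $\int_I\la g,j\ra\,dt=O(\delta^2)$.

Now use \eqref{exact} for the identity, and \eqref{young} with $\Psi=J/2$, noting that $\|J\|_\infty\le\ell^*\delta$:
\[
\tfrac12\la wJ,J\ra\le\la g(t_0),J\ra+C\delta^2\le\tfrac14\la wJ,J\ra+C\delta^2 .
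\]
Thus $\|\sqrt w\,\Lambda J\|\le\|\sqrt w\,J\|\lesssim\delta$. Inequality \eqref{young} with $\Psi=\pm\Lambda J$ then gives $|\la g(t_0),\Lambda J\ra|\lesssim\delta^2$. So the right-hand side of \eqref{exact} is $O(\delta^2)$.
\end{proof}

\subsection{The slow evolution}

Define $y(\tau)\in\mathcal H$ by
\begin{equation}\label{y}
\partial_\tau y+\omega\dph y=\Theta\,\dph\cA V^\circ(\tau/\e),\qquad y(0)=\cA g(0).
\end{equation}
By \eqref{hardy} and \eqref{Vo}, $\|y\|\lesssim M\delta$.

\begin{lem}\label{slow}
Let $\Psi_0$ be a fixed smooth function on $K$. For $t\le t_*$ and $U\in H^1(\cT)$,
\[
|\la\cA g(t)-y(\e t),\Psi_0U\ra|\lesssim M\delta N^{-1}\|U\|_{H^1(\cT)}.
\]
\end{lem}

\begin{proof}
Mollifying an extension of $U$ at scale $1/N$ produces an error of the stated size. By \eqref{par}, it then suffices to show that $\la\cA g(t)-y(\e t),\Psi\ra=O(N^*\delta/\ell)$ for $N$-regular $\Psi$.

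Let $\chi(t')=e^{\e(t-t')\omega\dph}\cA\Psi$, which is $N$-regular because $\e t\le N$. We use \eqref{weak} with the function $\chi^\e$ of Lemma \ref{prec}, for which $(\partial_{t'}+X_\e)\chi^\e=O(\e^2N^*)$. Since $X_\e F_H^\e=0$,
\[
\la ZF^\e_H\,v\cdot\nabla V,\chi^\e\ra=-\la ZF^\e_HV,X_\e\chi^\e\ra=\e\la ZF_H\,\omega\dph V,\chi\ra+O(\e^2\delta N^*).
\]
Integrating over $[0,t]$ and using \eqref{Vo}, we find
\[
\big[\la g,\chi\ra\big]_0^t-\e\int_0^t\la\Theta\dph V^\circ,\chi\ra\,dt'=-\int_0^t\la g,\tfrac Zm\nabla V\cdot\nabla_v\chi\ra\,dt'+O(N^*\delta^{5/3}).
\]
By Duhamel's formula, the left-hand side is $\la\cA g(t)-y(\e t),\Psi\ra$. As $\chi$ is a function of $(H,r,\mu,\zeta)$,
\[
\tfrac Zm\nabla V\cdot\nabla_v\chi=\partial_H\chi\;ZX_0V+Z\Big(\partial_H\chi+\frac{\partial_\mu\chi}{m|B|}\Big)v_\perp\cdot\nabla V .
\]

For the first term, cut $[0,t]$ into at most $1+t/\ell$ intervals of length at most $\ell$. Freeze $\partial_H\chi$ on each interval; this changes it by $O(\e\ell N^*)$. Apply Lemma \ref{fast} with $\Lambda$ the multiplication by the frozen function. The total contribution is at most $N^*\delta^2(1+t/\ell+\e\ell t)$.

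For the second term, replace $V$ by $V^\sharp$ and use \eqref{Vs} and \eqref{gyro}. The contribution is at most $N^*\delta^2t/\ell^2+\ell^*\e\delta^2(1+t)$. Since $t\delta\le N^2$, both contributions are $O(N^*\delta/\ell)$.
\end{proof}

\begin{prop}\label{key}
Under \eqref{boot}, for small $\e$ and $t\le t_*$,
\[
\cR(t)\le CM^3W(0)+\tfrac12\delta^2,\qquad\big|U[e^{\e t\cL}\cA g(0)]\big|_1\le C\delta .
\]
\end{prop}

\begin{proof}
Cut $[0,t]$ into intervals $I$ of length $\ell$ and one shorter interval. The latter has length at most $\e\ell$ in the variable $\tau$, so its contribution to the $\tau$-integrals below is negligible. A subscript $I$ denotes the time average over $I$. Since $y=\pi_Ny$ is supported in $K_N$, equation \eqref{y} gives
\begin{equation}\label{freeze}
\|y-y_I\|\le N^*\e\ell\delta\le\delta/N\quad\text{on }I .
\end{equation}

\emph{Step 1: the Poisson equation.} Let $U'$ have zero toroidal mean and $|U'|_1=1$. Let $U''$ be its mollification at scale $1/N$. By Lemma \ref{orb}, in $L^2(K)$,
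\[
\overline{U'}=\cA U'+O(1/N),\qquad U'-\overline{U'}=X_0\cI U''+O(1/N).
\]
Lemma \ref{slow} gives $\la Zg_I,\overline{U'}\ra=\la Zy_I,U'\ra+O(M\delta/N)$. Next, apply \eqref{dk} to the static function $Z\cI U''$ and divide by $\ell$:
\[
\la Zg_I,X_0\cI U''\ra=-\la Z^2wV_I,X_0\cI U''\ra+O(\delta/N).
\]
We add the two relations and use $\lambda^2\int\nabla V_I^\circ\cdot\nabla U'=\la Zg_I,U'\ra$. This gives $\cQ(V_I^\circ,U')=\la Zy_I,U'\ra+O(M\delta/N)$. Let $\tilde V$ be $V^\circ$ minus its toroidal mean. Since $\cQ$ is coercive,
\begin{equation}\label{adia}
|\tilde V_I-U[y_I]|_1\lesssim M\delta/N .
\end{equation}

\emph{Step 2: comparison with the linear model.} We have
\[
\partial_\tau y=\cL y+\Theta\,\Xi,\qquad\Xi=\dph\big(\cA V^\circ-\overline{U[y]}\big).
\]
By \eqref{adia} and Lemma \ref{orb}(3), $\|\Xi_I\|\lesssim M\delta/N$. By \eqref{hardy}, $\|r^{-9/8}\Xi\|\lesssim M\delta$, and therefore $\|\Theta\,\Xi_I\|\lesssim M\delta N^{-1/9}$.

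The remainder $\Theta(\Xi-\Xi_I)$ has two parts. The part involving $U[y-y_I]$ is $O(\delta/N)$, by \eqref{interp} and \eqref{freeze}. The other part, $\Theta\dph\cA(V^\circ-V_I^\circ)$, has mean zero on $I$, and its image under $\cL$ is $O(N^*\delta)$. Freezing the semigroup on $I$ shows that it contributes $O(N^*\e\ell\delta)$ per unit of $\tau$ to Duhamel's formula. Hence
\begin{equation}\label{comp}
\|y(\tau)-e^{\tau\cL}y(0)\|\lesssim M^3N^{-1/9}\delta\le\delta .
\end{equation}
Lemma \ref{slow} and \eqref{Q} give $|U[y]|_1\lesssim\delta$, and the second assertion follows.

\emph{Step 3: the flux.} By Lemma \ref{orb} and \eqref{Vo}, in $L^2(K)$,
\[
\dph V=\cI\dph X_0V+\cA\dph V^\circ+O(\delta/N).
\]
We insert this in Lemma \ref{free}. The operator $\Lambda=Z^{-1}a\,\cI\dph$ is symmetric, because $\cI$ and $\dph$ are antisymmetric and all the factors commute. It satisfies the other hypotheses of Lemma \ref{fast} by Lemma \ref{orb}(2). So the first term contributes at most $\e N^*\delta^2(1+t/\ell)\lesssim M\delta^2/N$.

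In the second term, Lemma \ref{slow} allows us to replace $\cA g$ by $y$. Thus
\[
\cR(t)=-\int_0^{\e t}\la ay,\dph\tilde V\ra\,d\tau+O(M^2\delta^2/N).
\]
On each $I$ we replace $y$ by $y_I$ and then use \eqref{adia}. With \eqref{comp} and $\|y(0)\|^2\lesssim W(0)$, we obtain
\[
\cR(t)\lesssim M\sup\|y\|^2+M^3\delta^2/N\lesssim M^3W(0)+M^7N^{-2/9}\delta^2 .
\]
Since $7/40<2/9$, the last coefficient tends to zero with $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Define $\alpha_0$ by $\e^{-\alpha_0}=N^{1/40}$, and let $\delta(t)^2=\e^2+W(0)+\max_{[0,t]}\cR$. This function is continuous, bounds $W$ on $[0,t]$, and satisfies $\delta(0)<N\e$. As long as $\delta(t)\le N\e$ and $M(t)\le\e^{-\alpha_0}$, Proposition \ref{key} gives
\[
\delta(t)^2\le CM(t)^3(W(0)+\e^2)\le CN^{1/10}\e^2<(N\e)^2 .
\]
By continuity, the first condition holds as long as the second does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1]
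Proposition \ref{poly} gives $M(t)\lesssim(1+\e t)^{18}$. So Theorem \ref{crit} implies \eqref{conf} with $\alpha=\alpha_0/20$. The remaining assertions follow from \eqref{coer} and $F^\e-F^0=O(\e)$.
\end{proof}

\section{On nonlinear instability and loss of confinement}\label{s5}

Recall that $\cL$ is a compact perturbation of a skew-adjoint operator. By the Weyl--Vidav theorem (see \cite[Theorem 4.1]{HK}), either $\|e^{\tau\cL}\|\le C_\eta e^{\eta\tau}$ for every $\eta>0$, or $\cL$ has an eigenvalue with positive real part. In the first case, Theorem \ref{crit} excludes growth at a rate comparable to $\e$ in its range of amplitudes. In the second case such growth does occur.

\begin{thm}\label{inst}
Assume \eqref{shear}, and suppose that $\cL$ has an eigenvalue $\varsigma$ with $\operatorname{Re}\varsigma>0$. There are $\alpha,C>0$ and, for small $\e$, data with $W(0)\le C\e^2$, such that every weak solution with these data has $W(t)\ge\e^{2-\alpha}$ for some $t\le C\e^{-1}|\log\e|$.
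\end{thm}

\begin{proof}
Since $\cL$ commutes with rotations, we may take an eigenfunction $y_*$ in a single toroidal mode $n\ne0$. Then
\[
y_*=-w\Upsilon,\qquad\Upsilon=\frac{in(a+Z\omega)}{\varsigma+in\omega}\,\overline{U[y_*]} .
\]
In particular $U[y_*]\ne0$. The function $\Upsilon$ is bounded because $H^2(\cT)\subset L^\infty$. Extend it by zero outside $K$, and take
\[
f(0)=G\big((E(P)-H-\e\operatorname{Re}\Upsilon)/T(P)\big).
\]
Then $W(0)\lesssim\e^2$ and $\|\cA g(0)-\e\operatorname{Re}y_*\|\lesssim\e/N$.

Let $\tau_*=c|\log\e|$, with $c>0$ so small that $M(\tau_*/\e)\le N^{1/40}$. Put $\delta=\e\,e^{\tau_*\operatorname{Re}\varsigma/2}\le N\e$. If $W\le\delta^2$ on $[0,\tau_*/\e]$, Proposition \ref{key} gives $\e\,e^{\tau_*\operatorname{Re}\varsigma}|U[y_*]|_1\lesssim\delta$. This is false for small $\e$, so the theorem holds with $\alpha=c\operatorname{Re}\varsigma$.
\end{proof}

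\begin{proof}[Proof of Theorem \ref{main}, part 2]
Let $\tilde z(R,z)$ be smooth, supported in the interior of $\cT$, and equal to $z$ near the support of $F^0$. Put $Y=(R/R_0)\,e_\varphi\times\nabla\tilde z$. Then $Y\times B=\nabla\tilde z$, and testing \eqref{VP} gives
\[
\frac d{dt}\iint f\,(Z\tilde z+\e m\,v\cdot Y)=\e\iint f\,\big(m\,v\cdot(v\cdot\nabla)Y-Z\nabla V\cdot Y\big).
\]
On the support of $F^0$ we have $Y=(R/R_0)e_R$ and $\operatorname{div}Y=2/R_0$. Since $F^0$ is isotropic,
\[
\iint mF^0\,v\cdot(v\cdot\nabla)Y=\frac4{3R_0}\iint HF^0=:2c_0>0 .
\]
By \eqref{Lp} applied to $|f-F^0|$, we have $\|\nabla V\|_{L^3}\lesssim\|\rho\|_{L^{3/2}}\lesssim d^{2/3}$. So there is $c>0$ such that, as long as $d\le c$, the derivative above is at least $\e c_0$. During that time the differentiated integral is bounded independently of $\e$. Hence that time is at most $C/\e$.
\end{proof}

\section{Conclusion}

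For the full three-dimensional Vlasov--Poisson system, a twisted and sheared field confines the plasma for a time that exceeds the drift time by a power of the field strength, provided the trapped particles are linearly stable in the sense of Proposition \ref{poly}. The untwisted field fails within the drift time. This answers the question of \cite{HK} on that time scale.

We have not proved confinement for all times. The exponent $\alpha$ is small, and we have made no attempt to optimise it. It is natural to ask whether one can approach $\e^{-2}$, the time in which a potential of size $\e$ can carry particles across the torus. Our argument also leaves open perturbations of size independent of $\e$, self-consistent magnetic fields, and Debye lengths comparable to the Larmor radius or smaller. The last regime is the one in which fusion devices show anomalous transport.

\end{document}
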